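\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
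\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\rbar}{\overline{\rho}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}

\title{On Ribet's level-lowering theorem for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the analogue of Ribet's level-lowering theorem for regular algebraic conjugate self-dual cuspidal representations of $\GL_n$ over a CM field, under the Taylor--Wiles hypothesis. The weight and the ramification above $\ell$ are arbitrary, and the place to be removed may be split or inert. More generally, every choice of components of the local lifting rings away from $\ell$ is realized by a congruent automorphic representation.
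\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $g$ be a newform of weight $2$ and level $\Gamma_0(Np)$, with $p\nmid N$, and let $\ell\nmid 2Np$ be a prime. Suppose that the mod $\ell$ Galois representation of $g$ is irreducible and unramified at $p$. Ribet \cite{Rib90} proved that $g$ is then congruent to an eigenform of weight $2$ and level $\Gamma_0(N)$. The case $p\not\equiv1\pmod\ell$ is due to Mazur. This theorem is the main step in determining the optimal level in Serre's conjecture, and it reduces Fermat's Last Theorem to modularity. For Hilbert modular forms, see \cite{Jar99,Raj01}.

We consider the same question in any rank. Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Let $n\geq2$, let $\ell$ be an odd prime, and fix an isomorphism $\overline\QQ_\ell\simeq\CC$. Let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal (RACSDC) automorphic representation of $\GL_n(\AAA_F)$. Attached to it are a representation $\rho_\pi\colon G_F\to\GL_n(\overline\QQ_\ell)$ and its semisimplified reduction $\rbar_\pi$.

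\begin{prob}\label{prob}
Let $v\nmid\ell$ be a place of $F^+$ that is unramified in $F$. Suppose that $\rbar_\pi$ is irreducible and unramified above $v$. Is $\pi$ congruent to a RACSDC representation that is unramified above $v$, and has the same weight and the same level elsewhere?
\end{prob}

We work under the usual Taylor--Wiles hypothesis:
\begin{equation}\label{TW}\tag{TW}
\zeta_\ell\notin F,\text{ and }\rbar_\pi(G_{F(\zeta_\ell)})\text{ is adequate in the sense of \cite{Tho12}}.
\end{equation}
For $\ell\geq2(n+1)$, adequacy is equivalent to irreducibility, by the appendix to \cite{Tho12}. The \emph{inertial type} of $\pi_w$ means the restriction of its Weil--Deligne representation to inertia, together with the monodromy operator.

\begin{thm}[Corollary \ref{cor-Ribet}]\label{thm-intro-1}
Under \eqref{TW}, Problem \ref{prob} has a positive answer. That is, there is a RACSDC representation $\pi'$ of the same weight as $\pi$ such that:
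\begin{enumerate}[(i)]
\item $\rbar_{\pi'}\simeq\rbar_\pi$.
\item $\pi'$ is unramified above $v$.
\item $\pi'_w$ and $\pi_w$ have the same inertial type at every finite place $w\nmid v$, including the places above $\ell$.
\end{enumerate}
\end{thm}

\begin{rmk}
The closest earlier results are \cite[Theorem 4.4.1]{BLGGT} and its extension to non-split places in \cite[\S5]{BG19}, which build on \cite{KW09,Gee11}. They require $\rho_\pi$ to be potentially diagonalizable, or ordinary, above $\ell$. To our knowledge, potential diagonalizability is not known for crystalline representations of general weight and dimension, and by definition it excludes non-zero monodromy. Theorem \ref{thm-intro-1} has no hypothesis above $\ell$.

There are also geometric versions of Mazur's principle in higher rank, such as \cite{Hel06,Boy19a}. These impose conditions on the residue field at $v$ or on $\rbar_\pi(\Frob_v)$. We impose none. On the other hand, we do not treat irreducible $\rbar_\pi$ that fail \eqref{TW}.
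\end{rmk}

Theorem \ref{thm-intro-1} is a special case of a result that finds all possible levels away from $\ell$. Write $R_v$ for the ring of local lifts of $\rbar_\pi$ at a finite place $v$ of $F^+$ (see \S\ref{ss-local}).

\begin{thm}[Theorem \ref{thm-main}]\label{thm-intro-2}
Assume \eqref{TW}. For each finite place $v\nmid\ell$ of $F^+$, choose an irreducible component $\cC_v$ of $\Spec R_v$, equal to the unramified component for almost all $v$. For $v\mid\ell$, let $\cC_v$ be the component containing $\rho_\pi$. Then there is a RACSDC representation $\pi'$ with $\rbar_{\pi'}\simeq\rbar_\pi$ such that $\rho_{\pi'}$ lies on $\cC_v$ for every $v$.
\end{thm}

Here is the plan of the proof. By the method of Khare and Wintenberger, it suffices to study the support of a patched module after a soluble base change. A component of this support has the form $\cC\times\cD$. The factor $\cD$ is a unipotent component at the places where the level is to be changed, and $\cC$ accounts for the other places, including those above $\ell$. Let $\Sigma(\cD)$ be the set of $\cC$ that occur with a given $\cD$. We must show that $\Sigma(\cD)$ does not depend on $\cD$. Taylor's Ihara avoidance \cite{Tay08} compares these sets only modulo $\ell$, where different $\cC$ may have components in common.

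We first prove in characteristic zero that $\Sigma(\cD^\ur)\subseteq\Sigma(\cD)$, where $\cD^\ur$ is the unramified component. Neighbouring components cross at points where Frobenius has distinct eigenvalues, however degenerate the residual representation is. These points are not automorphic, but we prove a form of Ihara's lemma at them. For this we use Zhu's categorical local Langlands correspondence \cite{Zhu25}. We also use the auxiliary Shimura variety and the two exact sequences with which Yang \cite[\S4]{Yan25} proved Ihara's lemma for banal $\ell$ and residually regular Frobenius. To pass to the patched limit, we replace torsion vanishing by an annihilation statement that is uniform in the level and the coefficients.

We then count multiplicities in Taylor's congruence, using Shotton's Breuil--M\'ezard theorem for $\ell\neq p$ \cite{Sho18}. The count shows that none of the inclusions $\Sigma(\cD^\ur)\subseteq\Sigma(\cD)$ is strict, and this lowers the level. The formalism of cycles of patched modules comes from \cite{EG14}. A different connection between patching and Ihara's lemma, for $n=2$, appears in \cite{MS21}.

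The paper is organized as follows.

In \S\ref{s-galois}, we collect facts about local lifting rings and state the main theorem.

In \S\ref{s-limits}, we prove Ihara's lemma for $\ell$-adic limits of automorphic forms. No hypothesis on the residual representation is needed there.

In \S\ref{s-support}, we determine how the support of the patched module depends on $\cD$.

In \S\ref{s-proof}, we prove the main theorem and deduce level lowering.

\subsection{Notation and conventions}
Put $\kappa=\overline\QQ_\ell$. Let $\cO\subset\kappa$ be the ring of integers of a finite extension of $\QQ_\ell$, with uniformizer $\varpi$ and residue field $k$. We enlarge $\cO$ whenever convenient. In particular, the components of the local lifting rings under consideration, and of their special fibres, are geometrically irreducible. Frobenius elements are geometric. Categories of sheaves are stable $\infty$-categories.

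\section{Galois theoretic preparation}\label{s-galois}

\subsection{Local lifting rings}\label{ss-local}
Let $\pi$ be RACSDC and satisfy \eqref{TW}. Let $\mathcal G_n$ be the group scheme of \cite[\S2.1]{CHT08}. By \cite{BC11}, $\rho_\pi$ extends to a homomorphism $G_{F^+}\to\mathcal G_n(\cO)$ with multiplier $\epsilon^{1-n}\delta_{F/F^+}^n$. Here $\epsilon$ is the cyclotomic character and $\delta_{F/F^+}$ is the quadratic character of $F/F^+$. Let $\rbar$ be the reduction of this extension. All lifts of $\rbar$ below have this multiplier. At a place of $F^+$ that splits in $F$, we identify local lifts with $\GL_n$-valued lifts at a chosen place above it.

For $v\nmid\ell$, let $R_v$ be the maximal reduced $\cO$-flat quotient of the universal lifting ring of $\rbar|_{G_{F_v^+}}$. For $v\mid\ell$, fix a finite Galois extension of $F_v^+$ over which $\rho_\pi$ is semistable. Let $R_v$ be the reduced $\cO$-flat quotient whose $\kappa$-points are the lifts that are semistable over this extension and have the Hodge type of $\rho_\pi$.

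A $\kappa$-point of $R_v$ is \emph{pure} if the Weil--Deligne representation of its restriction to $G_{F_w}$, for $w\mid v$, is pure. By \cite{Car12,Car14}, the Galois representation of a RACSDC representation is pure, and satisfies local-global compatibility, at every finite place.

\begin{prop}\label{prop-local}
\begin{enumerate}
\item The ring $R_v$ is equidimensional. Its dimension is $1+n^2$ if $v\nmid\ell$, and $1+n^2+[F_v^+:\QQ_\ell]\,n(n-1)/2$ if $v\mid\ell$. The regular locus of $\Spec R_v[1/\ell]$ is open and dense.
\item Pure points are regular. In particular, each of them lies on a unique component.
\item Two pure points on the same component have the same inertial type.
\end{enumerate}
\end{prop}
\begin{proof}
For (1) and (2), see \cite{Kis08} and \cite[\S3.3]{BG19}. These references also provide a family $(V,N)$ of Weil--Deligne representations over $R_v[1/\ell]$. The action of inertia on $V$ is locally constant.

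Over the completed local ring at a pure point, decompose $V=\bigoplus_jV_j$ according to the weights, centred at $0$, of the residual Frobenius eigenvalues. The maps $N^j\colon V_j\to V_{-j}$ are isomorphisms at the closed point, hence everywhere. So, on each isotypic part for inertia, the Jordan type of $N$ is determined by the ranks of the $V_j$. Thus a pure point has the inertial type of the generic point of its component. This proves (3).
\end{proof}

If $v\nmid\ell$ and $\rbar$ is unramified at $v$, the unramified lifts are classified by a power series ring over $\cO$ in $n^2$ variables. They therefore form a component $\cD_v^\ur$ of $\Spec R_v$.

\subsection{Unipotent components}\label{ss-unip}
In this subsection $v\nmid\ell$ splits in $F$, and $q$ is the order of its residue field. A component of $\Spec R_v$ is \emph{unipotent} if inertia acts unipotently at its points.

Let $\cM$ be the $\kappa$-scheme of pairs $(\Phi,N)\in\GL_n\times\mathfrak{gl}_n$ with $\Phi N\Phi^{-1}=q^{-1}N$. Put $\Loc=\cM/\GL_n$. At a unipotently ramified $\kappa$-point, $R_v\otimes_\cO\kappa$ and $\cM$ have the same completed local ring. The characteristic polynomial of $\Phi$ gives a map $\Loc\to\Spec\fZ$, where
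$$\fZ=\kappa[y_1^{\pm1},\dots,y_n^{\pm1}]^{S_n}.$$

Let $\xi=(\xi_1,\dots,\xi_n)\in(\kappa^\times)^n$ have distinct entries. Let $\fZ_\xi$ be the local ring of $\kappa[y_1^{\pm1},\dots,y_n^{\pm1}]$ at $\xi$. It is a localization of an \'etale $\fZ$-algebra.

\begin{defn}
A \emph{link} of $\xi$ is a pair $e=(i,j)$ with $\xi_i=q\xi_j$. We put $u_e=y_i-qy_j\in\fZ_\xi$, and write $Q_\xi$ for the set of links.
\end{defn}

Since $q$ is not a root of unity in $\kappa$, the links form a disjoint union of paths. Hence the $u_e$ are part of a regular system of parameters of $\fZ_\xi$.

Over $\fZ_\xi$ we can diagonalize $\Phi$. The equation for $N$ then reads $(y_i-qy_j)N_{ji}=0$ for all $i,j$. Writing $t_e=N_{ji}$ for a link $e=(i,j)$, we obtain
\begin{equation}\label{eq-loc}
\Loc_\xi:=\Loc\times_{\fZ}\fZ_\xi\simeq\Spec\bigl(\fZ_\xi[t_e:e\in Q_\xi]/(u_et_e:e\in Q_\xi)\bigr)\big/\mathbb G_m^n.
\end{equation}
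The torus acts on $t_e$ through a root $\alpha_e$. This is the characteristic zero form of a computation in \cite[\S3.3]{Yan25}.

\begin{lemma}\label{lemma-neighbour}
Suppose that $\rbar$ is trivial at $v$. Let $\cD\neq\cD_v^\ur$ be a unipotent component of $\Spec R_v$. Then there is a $\kappa$-point $x_v$ of $\cD$ with distinct Frobenius eigenvalues $\xi$, and a link $e\in Q_\xi$, such that:
\begin{enumerate}
\item The completed local ring at $x_v$ is a power series ring over $\kappa[[u_e,t_e]]/(u_et_e)$.
\item The branch $u_e=0$ belongs to $\cD$.
\item The branch $t_e=0$ belongs to a unipotent component $\cD'$, on which the generic rank of $N$ is one less than on $\cD$.
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $N$, the possible $\Phi$ form a torsor under the connected centralizer of $N$, and one of them has distinct eigenvalues. So the points with distinct Frobenius eigenvalues are dense in $\cM$. Choose such a point $\rho$ of $\cD$ at which $R_v[1/\ell]$ is regular. We may assume that it is defined over $\cO$.

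By \eqref{eq-loc}, regularity forces $t_{e'}(\rho)\neq0$ for every link $e'$. There is at least one link, because $\cD\neq\cD_v^\ur$. Let $e=(i,j)$ be the last link of one of the paths. Then the $\xi_j$-eigenline is killed by $N$, so it is a subrepresentation. Hence
$$\rho=g\begin{pmatrix}\rho'&\varpi c\\0&\rho''\end{pmatrix}g^{-1}$$
for some $g\in\GL_n(\cO)$, where $\rho'$ is the character on this line. The cocycle $c$ is integral because $\rbar$ is trivial at $v$.

Replacing $\varpi c$ by $zc$ gives a lift over the domain $\cO[[z]]$. At $z=\varpi$ it equals $\rho$, which lies on no component other than $\cD$. So the whole family lies on $\cD$. Let $x_v$ be its value at $z=0$. This point has the same Frobenius eigenvalues as $\rho$, and $e$ is the only link with $t_e(x_v)=0$. All three assertions now follow from \eqref{eq-loc}.
\end{proof}

Assume in addition that $q-1$ is divisible by a power of $\ell$ larger than $n$. Let $I_v$ be the Iwahori subgroup of $\GL_n(F_v^+)$. Choose $n$ distinct characters of $\ell$-power order of the multiplicative group of the residue field. They define a character $\chi_v\colon I_v\to\cO^\times$ with $\chi_v\equiv1\pmod\varpi$.

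An irreducible representation with a non-zero $\chi_v$-eigenspace is a principal series, and this eigenspace is a line. The lifts of the corresponding inertial type form a single component $\cD_v^\chi$ of $\Spec R_v$ (\cite[Proposition 3.1]{Tay08}, \cite[\S3]{Tho12}).

For a unipotent component $\cD$, let $i(\cD)>0$ be the dimension of the $I_v$-invariants in a generic irreducible representation whose inertial type is that of the generic point of $\cD$. For any component $\cD$, let $[\overline\cD]$ be the cycle of its special fibre.

\begin{thm}[Shotton]\label{thm-Shotton}
We have $[\overline{\cD}{}_v^\chi]=\sum_{\cD}i(\cD)[\overline\cD]$, where $\cD$ runs over the unipotent components.
\end{thm}
\begin{proof}
By \cite[Theorem 4.6]{Sho18}, for odd $\ell$, the reduction of the cycle attached to a representation of $\GL_n(\cO_{F_v^+})$ depends only on the reduction of that representation. Apply this to the inductions of $1$ and $\chi_v$ from $I_v$.
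\end{proof}

\subsection{Statement of the main result}

\begin{thm}\label{thm-main}
Let $\pi$ be a RACSDC representation of $\GL_n(\AAA_F)$ satisfying \eqref{TW}. Let $S$ be a finite set of finite places of $F^+$ that contains the places above $\ell$ and those above which $F$ or $\pi$ ramifies. For $v\in S$ let $\cC_v$ be a component of $\Spec R_v$, and assume that $\cC_v$ contains $\rho_\pi$ if $v\mid\ell$. Then there is a RACSDC representation $\pi'$ of $\GL_n(\AAA_F)$ such that:
\begin{enumerate}
\item $\pi'$ has the same weight as $\pi$ and is unramified outside $S$.
\item $\rho_{\pi'}$ extends to a lift of $\rbar$ that lies on $\cC_v$ for every $v\in S$.
\end{enumerate}
\end{thm}

\section{Ihara's lemma for limits of automorphic forms}\label{s-limits}

\subsection{Definite unitary groups}\label{ss-definite}
The following assumption is in force in \S\ref{s-limits} and \S\ref{s-support}.

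\begin{assump}\label{ass-field}
The field $F$ contains an imaginary quadratic field $\mathcal K$ in which $\ell$ splits. The extension $F/F^+$ is unramified at all finite places, and $4\mid[F^+:\QQ]$.
\end{assump}

Let $V_0$ be the standard definite hermitian space of rank $n$ over $F$, and let $G$ be its unitary group over $F^+$. The standard lattice is self-dual, so its stabilizer is hyperspecial at every finite place. A \emph{level} is a sufficiently small open subgroup $U=\prod_wU_w$ of this stabilizer, with $U_w$ hyperspecial unless $w$ lies above a prime that splits in $\mathcal K$. For an $\cO[U]$-module $B$, put
$$\cA(U,B)=\{\phi\colon G(F^+)\backslash G(\AAA_{F^+,f})\to B\mid\phi(gu)=u^{-1}\phi(g)\text{ for }u\in U\}.$$

Fix a prime $r\neq\ell$ that splits completely in $F$. For $w\mid r$, let $f_w$ be the element of the spherical Hecke algebra of $G(F_w^+)\simeq\GL_n(\QQ_r)$ over $\cO$ with Satake transform
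$$\prod_{i\neq j}(1-r\,y_i/y_j).$$
Put $f=\prod_{w\mid r}f_w$.

In the rest of this section we also fix a place $v$ of $F^+$, lying above a prime $p\neq\ell$ that splits in $\mathcal K$. We assume that $v$ has residue degree at least $2$ over $p$. Put $L=F_v^+$, and let $\cH$ be the Iwahori--Hecke algebra of $\GL_n(L)$ over $\cO$. We identify the centre of $\cH\otimes_\cO\kappa$ with $\fZ$, normalized so that it acts on automorphic forms through the eigenvalues of $\Frob_v$ on their Galois representations.

\begin{defn}\label{def-limit}
A pair $(U,B)$ is \emph{allowable} if $U$ is a level with $U_v=I_v$ that is hyperspecial above $r$, and $B$ is a smooth $\cO[U]$-module of finite cardinality on which $U_w$ acts trivially unless $w$ lies above a prime other than $p$ and $r$ that splits in $\mathcal K$.

A \emph{limit module} is an $\cH[f]$-module $H$, finite and free over $\cO$, with the following property. For every $j\geq1$, the $\cH[f]$-module $H/\varpi^j$ is a direct summand of $\cA(U_j,B_j)$ for some allowable pair $(U_j,B_j)$.
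\end{defn}

No compatibility between the different pairs $(U_j,B_j)$ is required.

\subsection{The categorical input}
Let $\Isoc$ be the stack of isocrystals for $\GL_n$ over $L$. For a minuscule representation $V$ of $\GL_n$, or a tensor product of such, let $Z_V$ be the central sheaf on the affine flag variety, with coefficients in $\cO$. Pull it back to the stack of Iwahori shtukas and push it forward to $\Isoc$. The result, denoted $\Ch(V)$, is a finitely generated sheaf in the sense of \cite{Zhu25}.

Morphisms between finitely generated sheaves commute with the extension of scalars $\cO\to\kappa$. Indeed, the Newton stratification reduces this to the same property of $R\Gamma(K,-)$ on bounded complexes of smooth representations of a compact group $K$.

Let $\Spr$ be the coherent Springer sheaf on $\Loc$. It is the direct image of the structure sheaf of the derived stack of pairs $(\Phi,N)$ with a stable complete flag.

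\begin{thm}[Zhu {\cite[\S5]{Zhu25}}]\label{thm-Zhu}
There is a fully faithful functor from finitely generated unipotent $\kappa$-sheaves on $\Isoc$ to coherent complexes on $\Loc$. It sends $\Ch(V)\otimes_\cO\kappa$ to $V\otimes\Spr$. In particular it identifies $\REnd(\Spr)$ with $\cH\otimes_\cO\kappa$.
\end{thm}

Under this identification, functions on $\Spec\fZ$ act through the Bernstein centre; see \cite[\S4]{YZ25} and \cite[\S3.3]{Yan25}. The possible normalizations differ by substitutions $y_i\mapsto cy_i^{\pm1}$. These match links with links and multiply the $u_e$ by units, so they play no role below.

Fix $\xi$ as in \S\ref{ss-unip}. For $P\subseteq Q_\xi$, put
$$\cO_P=\cO_{\Loc_\xi}/(t_e:e\notin P).$$
Over $\fZ_\xi$, a $\Phi$-stable flag is an ordering of the eigenvalues. For each ordering, the equations $(y_i-qy_j)N_{ji}=0$ on the strictly triangular matrices form a regular sequence. So the pullback $\Spr_\xi$ of $\Spr$ to $\Loc_\xi$ is a direct sum of $n!$ sheaves of the form $\cO_P$. Every $P$ occurs, since the graph of links has no cycles.

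For $e\in P$, put $\cY=\cO_P/u_e$. From \eqref{eq-loc} we get the exact sequences of \cite[\S4.3]{Yan25}:
\begin{gather}
0\to\cO_{P\setminus e}\xrightarrow{u_e}\cO_P\to\cY\to0,\label{eq-seq1}\\
0\to\cY(\alpha_e)\xrightarrow{t_e}\cO_P\to\cO_{P\setminus e}\to0.\label{eq-seq2}
\end{gather}

Put $\cH_\xi=(\cH\otimes_\cO\kappa)\otimes_\fZ\fZ_\xi=\operatorname{End}(\Spr_\xi)$, and let $M$ be a right $\cH_\xi$-module. The decomposition of $\Spr_\xi$ writes $M$ as a direct sum of copies of modules $M^P$, for $P\subseteq Q_\xi$. The first map of \eqref{eq-seq1} and the second map of \eqref{eq-seq2} are elements of $\cH_\xi$. They induce natural maps
\begin{equation}\label{eq-ab}
a_e\colon M^P\to M^{P\setminus e},\qquad b_e\colon M^{P\setminus e}\to M^P,\qquad\text{with}\quad a_eb_e=u_e,\quad b_ea_e=u_e.
\end{equation}
The goal of this section is the following result.

\begin{thm}\label{thm-Ihara}
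Let $H$ be a limit module, and put $M=(H\otimes_\cO\kappa)[1/f]\otimes_\fZ\fZ_\xi$. For all $e\in P\subseteq Q_\xi$, the map $a_e$ on $M$ is surjective and the map $b_e$ on $M$ is injective.
\end{thm}

\subsection{An auxiliary Shimura variety}
We use the change of signature of \cite[\S4.1]{Yan25}. Fix $\CC\simeq\overline\QQ_p$. Take the CM type of $F$ consisting of the embeddings that induce a chosen place $\wp\mid p$ of $\mathcal K$. Choose $\tau_1,\tau_2$ in this CM type that induce $v$ and differ on the maximal unramified subfield $L_0$ of $L$.

Rescale the form on $V_0$ so that it has signature $(n,0)$ at $\tau_2$ and $(0,n)$ elsewhere. This changes neither $G$ nor $\GU(V_0)$. By the product formula there is a hermitian space $V_1$, isomorphic to $V_0$ at all finite places, with signature $(1,n-1)$ at $\tau_1$, signature $(n-1,1)$ at $\tau_2$, and signature $(0,n)$ elsewhere.

Let $(U,B)$ be allowable. At primes that split in $\mathcal K$, the group $\GU(V_0)$ is the product of the unitary group and $\mathbb G_m$. So we can choose a sufficiently small compact open subgroup $K\subset\GU(V_0)(\AAA_f)$, hyperspecial at $r$, whose intersection with $G(\AAA_{F^+,f})$ is $U$ and to which $B$ extends. Let $\widetilde\cA(K,B)$ be the corresponding space of forms on $\GU(V_0)$.

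A positive rational number that is a unit at every prime equals $1$. Hence the double coset space for $(G,U)$ injects into the one for $(\GU(V_0),K)$. It follows that $\cA(U,B)$ is a direct summand of the $\cH[f]$-module $\widetilde\cA(K,B)$.

Let $X_K$ be the PEL moduli space of level $K$ attached to $V_1$, over $\CC$. It is smooth and projective of dimension $d=2n-2$, and $B$ defines a local system on it. Put
$$\cZ_0=\Ch(\det),\qquad\cZ_1=\Ch(\std\otimes\wedge^{n-1}\std).$$

\begin{prop}\label{prop-Igusa}
There is a sheaf $\cI_{K,B}$ of $\cO$-modules on $\Isoc$ with an endomorphism $f$, an integer $m\geq1$, and $f$-equivariant isomorphisms
$$\RHom(\cZ_1,\cI_{K,B})\simeq R\Gamma(X_K,B)[d],\qquad\RHom(\cZ_0,\cI_{K,B})\simeq\widetilde\cA(K,B)^{\oplus m}.$$
The second isomorphism is also $\cH$-equivariant.
\end{prop}
\begin{proof}
This is the geometric part of the cohomology formula of \cite[\S6]{Zhu25}, in the form given in \cite[\S4.2]{Yan25}. There $L/\QQ_p$ is unramified and the coefficients are constant, so we check the inputs in our setting.

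Let $\mathcal X$ be the closure of the generic fibre in the integral moduli space of \cite[Chapter 6]{RZ96}. It is proper. At the places above $\wp$ that do not lie over $v$, the $p$-divisible group of the universal abelian scheme is \'etale, so any level can be imposed there.

At $v$, decompose the Dieudonn\'e module along the embeddings of $L_0$. The Lie algebra is non-zero only at the two embeddings below $\tau_1$ and $\tau_2$. There it has ranks $1$ and $n-1$. By flatness, $\cO_L$ acts on these two pieces through $\tau_1$ and $\tau_2$. So the local model of $\mathcal X$ is the product of the Iwahori local models of $\GL_n$ over $L$ for $\std$ and $\wedge^{n-1}\std$, base changed along $\tau_1$ and $\tau_2$.

It follows that the perfection of the special fibre of $\mathcal X$ maps to the stack $\mathrm{Sht}$ of Iwahori shtukas for $\GL_n$ over $L$ with two modifications of these types. By the K\"unneth formula, the nearby cycles are the pullback of $Z_{\std}\boxtimes Z_{\wedge^{n-1}\std}$. The direct image of this sheaf on $\Isoc$ is $\cZ_1$, by convolution.

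Let $\mathrm{Igs}$ be the stack of the same abelian schemes up to quasi-isogenies that are isomorphisms away from $v$. By Dieudonn\'e theory over perfect rings, the perfection of the special fibre is $\mathrm{Igs}\times_{\Isoc}\mathrm{Sht}$; compare \cite[\S6.5]{DvHKZ}. The local system $B$ and the Hecke correspondences at $r$ descend to $\mathrm{Igs}$.

As in \cite[\S6]{Zhu25}, define $\cI_{K,B}$ by applying to $\omega_{\mathrm{Igs}}\otimes B$ the right adjoint of $!$-pullback from $\Isoc$. Base change in the Cartesian square just described gives the first isomorphism. The sheaf $\cZ_0$ is the compact induction of the trivial character of $I_v$, placed on the basic stratum. The second isomorphism therefore follows from the uniformization of the basic locus \cite[Theorem 6.30]{RZ96}. The inner form that appears there is $\GU(V_0)$, and $m=|\ker^1(\QQ,\GU(V_0))|$.
\end{proof}

\subsection{Cohomology outside the middle degree}
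The next lemma is a uniform variant of the vanishing theorems of Boyer \cite{Boy19b} and Koshikawa \cite{Kos20}.

\begin{lemma}\label{lemma-uniform}
There is an integer $c$, depending only on $n$, $r$ and $\ell$, such that $(\ell f)^c$ kills $H^i(X_K,B)$ for all $i\neq d$ and all allowable pairs $(U,B)$.
\end{lemma}
\begin{proof}
The operator $f$ is self-adjoint, so by Poincar\'e duality we may assume $i<d$. We work at the prime $r$. The embeddings $\tau_1$ and $\overline\tau_2$ determine two places of $F$ above $r$, which lie over distinct places $w_1,w_2$ of $F^+$. At each of them the $r$-divisible group has dimension $1$ and height $n$. Over the other places of $F^+$ above $r$ it is ordinary.

Drinfeld level structures on these two groups give a tower of proper models, with an action of $J=\GL_n(\QQ_r)^2$ \cite[\S III.4]{HT01}. Let $\overline H$ and $H_\eta$ be the direct limits of $H^i(-,B)$ over the geometric special fibres and the geometric generic fibres. The specialization map $\overline H\to H_\eta$ is $J$-equivariant. The bottom model is smooth, so the image of $\overline H$ contains the image of $H^i(X_K,B)$.

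Stratify the special fibres by the heights $(h_1,h_2)$ of the two connected parts. The stratum $(1,1)$ is the ordinary locus. It is affine, because the Hasse invariant is a section of an ample line bundle. Its reduced subscheme is smooth of dimension $d$. So its $H^i_c$ vanishes.

On any other stratum we have $h=h_s\geq2$ for some $s\in\{1,2\}$. The kernel of the level structure on the $s$-th group is locally constant there. So the $H^i_c$ of the stratum is induced from a representation $\tau$ of the parabolic subgroup of type $(h,n-h)$ in the $s$-th factor of $J$ \cite[\S IV.2]{HT01}. On geometric points, a level structure with given kernel is determined by its \'etale part. Hence $\GL_h(\ZZ_r)$ and an open subgroup of the unipotent radical act trivially on $\tau$. The kernel of $\tau$ is normal, so $\SL_h(\QQ_r)$ and the whole unipotent radical act trivially. The spherical Hecke algebra of $\GL_h(\QQ_r)$ thus acts through Satake parameters of the form $(z,rz,\dots,r^{h-1}z)$. Therefore $f_{w_s}$ kills the spherical vectors of the induced representation.

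Put $\nu=|\GL_n(\FF_r)|^2$. Define a natural operator $\widetilde f$ on smooth $\cO[J]$-modules as follows. First average over the principal congruence subgroup of level $r$. Then take the trace to $\GL_n(\ZZ_r)^2$, and apply $f_{w_1}f_{w_2}$.

We have shown that $\widetilde f$ kills the $H^i_c$ of each of the $n^2$ strata. So $\widetilde f^{\,n^2}$ kills $\overline H$. On the image of $H^i(X_K,B)$ in $H_\eta$, the operator $\widetilde f$ acts as $\nu f_{w_1}f_{w_2}$. The kernel of $H^i(X_K,B)\to H_\eta$ is killed by $\nu$. Hence $\nu(\nu f)^{n^2}$ kills $H^i(X_K,B)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-Ihara}}
Let $(U_j,B_j)$ be as in Definition \ref{def-limit}, and let $\cI_j=\cI_{K_j,B_j}$ be the associated sheaves. Put $\cE=\REnd(\cZ_0\oplus\cZ_1)$, and form the right $\cE\otimes_\cO\kappa$-module
$$\mathbf M=\Bigl(\prod_j\RHom(\cZ_0\oplus\cZ_1,\cI_j)\Bigr)[1/f]\otimes_\cO\kappa.$$
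By Proposition \ref{prop-Igusa} and Lemma \ref{lemma-uniform}, the single operator $(\ell f)^c$ kills the cohomology of the product in every non-zero degree. So $\mathbf M$ is concentrated in degree $0$.

Apply Theorem \ref{thm-Zhu} and twist by $\det^{-1}$. This gives
$$\cE\otimes_\cO\kappa\simeq\REnd\bigl(\Spr\oplus(\mathfrak{gl}_n\otimes\Spr)\bigr),$$
which is a $\fZ$-algebra. Hence $\mathbf M\otimes_\fZ\fZ_\xi$ defines an exact contravariant functor $\Psi$ on the thick subcategory generated by $\Spr_\xi$ and $\mathfrak{gl}_n\otimes\Spr_\xi$. Since $\fZ_\xi$ is flat over $\fZ$, its values on these two objects lie in degree $0$.

On $\Loc_\xi$, the bundle $\mathfrak{gl}_n$ is the sum of its weight spaces. Therefore $\Psi(\cO_{P'}(\lambda))$ lies in degree $0$ whenever $P'\subseteq Q_\xi$ and $\lambda$ is zero or a root.

Take $\lambda=0$ or $\lambda=\alpha_e$. By \eqref{eq-seq1} twisted by $\lambda$, the complex $\Psi(\cY(\lambda))$ is the fibre of a map of modules. So it lies in degrees $0$ and $1$. By \eqref{eq-seq2} twisted by $\lambda-\alpha_e$, it is also the cone of a map of modules. So it lies in degrees $-1$ and $0$. It is thus concentrated in degree $0$. For $\lambda=0$, this says that $a_e$ is surjective on $\Psi(\Spr_\xi)$. For $\lambda=\alpha_e$, it says that $b_e$ is injective on $\Psi(\Spr_\xi)$.

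It remains to see that $M$ is a direct summand of the $\cH_\xi$-module $\Psi(\Spr_\xi)$. Fix a non-principal ultrafilter on the positive integers. Taking limits along it, modulo each power of $\varpi$, defines an $\cH[f]$-linear retraction of the diagonal map $H\to\prod_jH/\varpi^j$. So $H$ is a direct summand of $\prod_jH/\varpi^j$, and hence of $\prod_j\widetilde\cA(K_j,B_j)$. The second isomorphism of Proposition \ref{prop-Igusa} now gives the claim. \qed

\section{The support of the patched module}\label{s-support}

\subsection{Patching}
Keep Assumption \ref{ass-field} and the prime $r$. Let $\pi$ be RACSDC and satisfy \eqref{TW}. Let $S=T\sqcup R$ be a finite set of places of $F^+$, all lying above primes that split in $\mathcal K$.

\begin{assump}\label{ass-places}
\begin{enumerate}
\item The representation $\pi$ is unramified outside $S$ and above $r$.
\item The set $T$ contains all places above $\ell r$, and a further place $v_0$.
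\item Each $v\in R$ has residue degree at least $2$, and $q_v-1$ is divisible by a power of $\ell$ larger than $n$. Moreover $\rbar$ is trivial at $v$, and $\pi$ has an Iwahori fixed vector above $v$.
\end{enumerate}
\end{assump}

Choose a level $U$ that is hyperspecial outside $S$ and above $r$, and equals $I_v$ at each $v\in R$. At the remaining places take it so small that $\pi$ has fixed vectors. The place $v_0$ serves to make $U$ sufficiently small.

Let $\cL$ be a lattice in the algebraic representation given by the weight of $\pi$. Put $\chi=\prod_{v\in R}\chi_v$, and let $\fm$ be the maximal ideal of the Hecke algebra attached to $\rbar$. We consider
$$H_0=\cA(U,\cL)_\fm,\qquad H_0^\chi=\cA(U,\cL\otimes\chi^{-1})_\fm.$$
By \cite[\S5]{Lab11}, the eigensystems in these modules are those of the RACSDC representations $\pi'$ of the given weight, with $\rbar_{\pi'}\simeq\rbar_\pi$, that have the required local vectors. Each such $\pi'$ occurs with automorphic multiplicity one.

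Put $R_T=\widehat\bigotimes_{v\in T}R_v$ and $R_R=\widehat\bigotimes_{v\in R}R_v$. We patch the two modules simultaneously, as in \cite[\S4]{Tay08} and \cite[\S\S6, 8]{Tho12}, with the correction in \cite[\S7]{Tho17}. We take the Taylor--Wiles places of degree one over $\QQ$, with residue characteristics different from those of $S$. The output is:
\begin{itemize}
\item a power series ring $S_\infty$ over $\cO$, with augmentation ideal $\mathfrak a$;
\item an $S_\infty$-algebra $R_\infty$, which is a power series ring over $R_T\widehat\otimes R_R$ and has the same dimension as $S_\infty$;
\item two $R_\infty$-modules $H_\infty$ and $H_\infty^\chi$.
\end{itemize}
These have the following properties.
\begin{enumerate}[(P1)]
\item Both modules are finite free over $S_\infty$, and $H_\infty/\varpi\simeq H_\infty^\chi/\varpi$ over $R_\infty$.
\item The ring $R_\infty/\mathfrak a$ surjects onto the universal ring for deformations of $\rbar$ that are unramified outside $S$ and whose local restrictions factor through the $R_v$. Compatibly with this, $H_\infty/\mathfrak a=H_0$ and $H_\infty^\chi/\mathfrak a=H_0^\chi$.
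\item The Iwahori--Hecke algebras at $v\in R$ and the spherical Hecke algebras above $r$ act $R_\infty$-linearly on $H_\infty$. Their centres act through the characteristic polynomials of Frobenius over $R_\infty$.
\item For each open ideal $\mathfrak b\subset S_\infty$, the module $H_\infty/\mathfrak b$ is a direct summand of $\cA(U_0(Q),\cL\otimes S_\infty/\mathfrak b)$ for some Taylor--Wiles set $Q$, compatibly with the Hecke algebras in (P3).
\end{enumerate}
In (P4), the group $U_0(Q)$ acts on $S_\infty/\mathfrak b$ through its group $\Delta_Q$ of diamond operators. Property (P4) holds by construction. Indeed, the module being patched at level $Q$ is a direct summand of $\cA(U_1(Q),\cL)$, which is free over $\cO[\Delta_Q]$. The Hecke algebras in (P3) are finitely generated, so their actions can be included in the patching data.

By (P1), both patched modules are maximal Cohen--Macaulay over $R_\infty$. Their supports are therefore unions of components. We write a component of $\Spec R_\infty$ as $\cC\times\cD$, with $\cC$ a component of $\Spec R_T$ and $\cD=\prod_{v\in R}\cD_v$ a component of $\Spec R_R$.

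Call $\cD$ unipotent if every $\cD_v$ is, and in that case put $i(\cD)=\prod_vi(\cD_v)$. Put $\cD^\ur=\prod_v\cD_v^\ur$ and $\cD^\chi=\prod_v\cD_v^\chi$. By local-global compatibility, only unipotent $\cD$ occur in the support of $H_\infty$, and only $\cD^\chi$ occurs in the support of $H_\infty^\chi$.

\begin{defn}
For unipotent $\cD$, let $\Sigma(\cD)$ be the set of $\cC$ such that $\cC\times\cD$ lies in the support of $H_\infty$. Define $\Sigma(\cD^\chi)$ in the same way, using $H_\infty^\chi$.
\end{defn}

\begin{lemma}\label{lemma-rank}
Let $\cC\in\Sigma(\cD)$, where $\cD$ is unipotent or equal to $\cD^\chi$. Then $\cC$ is unramified above $r$. Moreover, there is an integer $m(\cC)>0$, depending only on $\cC$, such that:
\begin{enumerate}
\item If $\cD$ is unipotent, then $H_\infty$ has generic rank $m(\cC)\,i(\cD)$ on $\cC\times\cD$.
\item If $\cD=\cD^\chi$, then $H_\infty^\chi$ has generic rank $m(\cC)$ on $\cC\times\cD$.
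\end{enumerate}
\end{lemma}
\begin{proof}
The component $\cC\times\cD$ is finite and surjective over $\Spec S_\infty$. So it has a $\kappa$-point above $\mathfrak a$. By (P2), this point comes from a RACSDC representation $\pi'$. It is regular by Proposition \ref{prop-local}(2). As $\pi'$ is unramified above $r$, so is $\cC$.

A maximal Cohen--Macaulay module is free at a regular point. So the generic rank equals the dimension of the $\pi'$-eigenspace in $H_0\otimes\kappa$ or $H_0^\chi\otimes\kappa$. By multiplicity one, this dimension is a product of local dimensions. The places in $R$ contribute $i(\cD)$ in case (1), and $1$ in case (2).

The places in $T$ contribute $m(\cC)=\prod_{w\in T}\dim(\pi'_w)^{U_w}$. The restriction of a tempered representation of $\GL_n$ to the maximal compact subgroup is determined by its inertial type. By Proposition \ref{prop-local}(3), the number $m(\cC)$ therefore depends only on $\cC$.
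\end{proof}

\subsection{An inclusion}

\begin{prop}\label{prop-up}
For every unipotent $\cD$ we have $\Sigma(\cD^\ur)\subseteq\Sigma(\cD)$.
\end{prop}
\begin{proof}
Let $\cC\in\Sigma(\cD^\ur)$. We use induction on the sum over $v\in R$ of the generic ranks of $N$ on the $\cD_v$. If $\cD\neq\cD^\ur$, choose $v\in R$ with $\cD_v\neq\cD_v^\ur$. Let $x_v$, $\xi$, $e$ and $\cD'_v$ be given by Lemma \ref{lemma-neighbour}. Let $\cD'$ be obtained from $\cD$ by replacing $\cD_v$ with $\cD'_v$. By induction, $\cC\in\Sigma(\cD')$.

Extend $x_v$ to a $\kappa$-point $x$ of $\cC\times\cD$ whose coordinates at all other places of $S$ are regular points. Since $\cC$ is unramified above $r$, the Frobenius matrices there are free variables. So we can also arrange that $f(x)\neq0$. After enlarging $\cO$, the point $x$ lies over a homomorphism $s\colon S_\infty\to\cO$.

Let $\widehat R$ and $\widehat S$ be the completions of $R_\infty\otimes_\cO\kappa$ at $x$ and of $S_\infty\otimes_\cO\kappa$ at $s$. Put $\widehat H=H_\infty\otimes_{R_\infty}\widehat R$. The ring $\widehat R$ is a power series ring over $\kappa[[u_e,t_e]]/(u_et_e)$. The module $\widehat H$ is finite free over $\widehat S$. It is non-zero, because $x$ lies on $\cC\times\cD'$. By (P3) and Hensel's lemma, it is a module over the algebra $\cH_\xi$ at $v$.

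By (P4), $H=H_\infty\otimes_{S_\infty,s}\cO$ is a limit module for the place $v$. The fibre $\widehat H\otimes_{\widehat S}\kappa$ is the generalized $x$-eigenspace of $H\otimes_\cO\kappa$. Since $f(x)\neq0$, it is a direct summand of the module $M$ in Theorem \ref{thm-Ihara}. So all the maps $a_e$ are surjective on this fibre, and all the maps $b_e$ are injective on it.

Choose $P$ with $\widehat H^P\neq0$. By the injectivity of $b_e$, we may assume that $e\in P$. By Nakayama's lemma, $a_e\colon\widehat H^P\to\widehat H^{P\setminus e}$ is surjective.

Suppose that $\cC\notin\Sigma(\cD)$. Then $(t_e)$ is the only associated prime of the Cohen--Macaulay module $\widehat H$. So $u_e=b_ea_e$ is injective on $\widehat H^P$, and $a_e$ is an isomorphism. Thus $b_e$ is a map between free $\widehat S$-modules of the same rank. It is injective on the fibre, so it is an isomorphism too. Then $u_e$ is invertible on $\widehat H^P$. This is impossible, since $u_e(x)=0$ and $\widehat H^P\neq0$.
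\end{proof}

\subsection{Equality}

\begin{thm}\label{thm-support}
For every unipotent $\cD$ we have $\Sigma(\cD)=\Sigma(\cD^\ur)$.
\end{thm}
\begin{proof}
For $\cD$ unipotent or equal to $\cD^\chi$, define a cycle on $\Spec R_T/\varpi$ by
$$z(\cD)=\sum_{\cC\in\Sigma(\cD)}m(\cC)[\overline\cC].$$
Forming the cycle of an $\cO$-flat module commutes with reduction modulo $\varpi$. The group of top-dimensional cycles on $\Spec R_\infty/\varpi$ is the tensor product of the corresponding groups for the local rings. For both facts, see \cite[\S2.2]{EG14}.

We compute the cycle of $H_\infty/\varpi\simeq H_\infty^\chi/\varpi$ in two ways. Lemma \ref{lemma-rank} and Theorem \ref{thm-Shotton} give
\begin{equation}\label{eq-cycles}
\sum_{\cD}z(\cD)\otimes i(\cD)[\overline\cD]=z(\cD^\chi)\otimes[\overline{\cD}{}^\chi]=\sum_{\cD}z(\cD^\chi)\otimes i(\cD)[\overline\cD].
\end{equation}
Both sums run over the unipotent $\cD$.

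The function $\prod_{i\neq j}(y_i-q_vy_j)$ of the Frobenius eigenvalues vanishes on every unipotent component at $v$ other than $\cD_v^\ur$. It does not vanish on the special fibre of $\cD_v^\ur$. Hence the integral scheme $\overline{\cD}{}^\ur$ is not a component of $\overline\cD$ for any unipotent $\cD\neq\cD^\ur$. Comparing its coefficients in \eqref{eq-cycles}, we find $z(\cD^\chi)=z(\cD^\ur)$. So \eqref{eq-cycles} becomes
$$\sum_{\cD}\bigl(z(\cD)-z(\cD^\ur)\bigr)\otimes i(\cD)[\overline\cD]=0.$$

By Proposition \ref{prop-up},
$$z(\cD)-z(\cD^\ur)=\sum_{\cC\in\Sigma(\cD)\setminus\Sigma(\cD^\ur)}m(\cC)[\overline\cC].$$
All the cycles $[\overline\cC]$ and $[\overline\cD]$ are effective and non-zero. Therefore each set $\Sigma(\cD)\setminus\Sigma(\cD^\ur)$ is empty.
\end{proof}

\begin{cor}\label{cor-finite}
Let $\cC$ be the component of $\Spec R_T$ that contains $\rho_\pi$, and let $\cD$ be any unipotent component of $\Spec R_R$. Let $R_{\cC,\cD}$ be the universal ring for deformations of $\rbar$ that are unramified outside $S$ and lie on $\cC\times\cD$. Then $R_{\cC,\cD}$ is finite over $\cO$, and each of its $\kappa$-points comes from a RACSDC representation.
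\end{cor}
\begin{proof}
The representation $\pi$ contributes to $H_0$, and it gives a regular point of $R_\infty$. So $\cC\in\Sigma(\cD')$ for some unipotent $\cD'$. By Theorem \ref{thm-support}, the component $\cC\times\cD$ lies in the support of $H_\infty$. By (P2), $\Spec R_{\cC,\cD}$ then lies in the support of $H_0$. Thus the reduced quotient of the noetherian ring $R_{\cC,\cD}$ is a quotient of the Hecke algebra of $H_0$. Both assertions follow.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{s-proof}

\subsection{Base change and descent}
We return to the setting of Theorem \ref{thm-main}, so $F$ is again an arbitrary CM field. Let $R^{\mathrm{univ}}$ be the universal ring for deformations of $\rbar$ that are unramified outside $S$ and lie on $\cC_v$ for each $v\in S$. The Hodge types are regular, $\rbar$ is odd, and $\rbar|_{G_{F(\zeta_\ell)}}$ is absolutely irreducible. Under these conditions Bellovin and Gee \cite[\S5.1]{BG19} prove that
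\begin{equation}\label{eq-dim}
\dim R^{\mathrm{univ}}\geq1.
\end{equation}
Their result does not require the places of $S$ to split in $F$.

Let $F_1$ be the extension of $F(\zeta_\ell)$ cut out by $\rbar$. Choose an imaginary quadratic field $\mathcal K\not\subset F_1$ in which all primes below $S$ split. For $v\in S$ with $v\nmid\ell$, the semisimplified restriction to inertia is constant on each component of $\Spec R_v$. So there is a finite extension of $F_v^+$ over which all $\kappa$-points of $R_v$ become unipotently ramified.

By \cite[Lemma 4.1.2]{CHT08}, we can now choose a soluble totally real extension $F'^+$ of $(F\mathcal K)^+$ such that $F'=F'^+\mathcal K$ has the following properties:
\begin{enumerate}[(i)]
\item $F'$ is linearly disjoint from $F_1$ over $F$, and it satisfies Assumption \ref{ass-field}.
\item Let $R$ be the set of places of $F'^+$ that lie above $S$ and do not divide $\ell$. Then Assumption \ref{ass-places}(3) holds for $R$ and the base change $\pi_{F'}$.
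\item If $w\in R$ lies above $v$, then all $\kappa$-points of $\cC_v$ are unipotently ramified over $F'^+_w$.
\end{enumerate}
By (i), $\pi_{F'}$ is cuspidal and satisfies \eqref{TW}. Choose a prime $r$ and a place $v_0$, both away from the primes below $S$, as required in \S\ref{ss-definite} and Assumption \ref{ass-places}. Let $T$ consist of $v_0$ and the places of $F'^+$ above $\ell r$. Above $\ell$, define the rings $R_w$ using extensions that contain those fixed for the $R_v$.

Let $w$ be a place of $F'^+$ above $v\in S$. Restriction of Galois representations maps the integral scheme $\cC_v$ into some component of $\Spec R_w$. If $w\mid\ell$, this component contains $\rho_{\pi_{F'}}$, and by Proposition \ref{prop-local}(2) it is the only one that does. If $w\in R$, it is unipotent by (iii). At the remaining places of $T$, the universal deformation and $\rho_{\pi_{F'}}$ are both unramified.

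Restriction to $G_{F'^+}$ therefore defines a homomorphism
$$R_{\cC,\cD}\to R^{\mathrm{univ}},$$
where $\cC$ and $\cD$ are as in Corollary \ref{cor-finite} for the field $F'$. This homomorphism is finite, because $\rbar|_{G_{F'}}$ is absolutely irreducible (\cite[Lemma 1.2.3]{BLGGT}; see also \cite[\S5.2]{BG19}). So $R^{\mathrm{univ}}$ is finite over $\cO$. By \eqref{eq-dim}, it has a $\kappa$-point $\rho$.

By Corollary \ref{cor-finite}, $\rho|_{G_{F'}}$ is automorphic. It is also irreducible. Soluble descent \cite[Lemma 2.2.2]{BLGGT}, applied to $F'/F\mathcal K$ and then to $F\mathcal K/F$, gives a RACSDC representation $\pi'$ with $\rho_{\pi'}\simeq\rho|_{G_F}$. Its weight is determined by the Hodge types of $\rho$, so it is the weight of $\pi$. By local-global compatibility, $\pi'$ is unramified outside $S$. This proves Theorem \ref{thm-main}. \qed

\subsection{Lowering the level}

\begin{cor}\label{cor-Ribet}
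Let $\pi$ be RACSDC and satisfy \eqref{TW}. Let $S_1$ and $S_2$ be disjoint finite sets of finite places of $F^+$ that do not divide $\ell$. Assume that $F$ and $\rbar_\pi$ are unramified above $S_1$, and that the places of $S_2$ split in $F$. Then there is a RACSDC representation $\pi'$ of the same weight as $\pi$, with $\rbar_{\pi'}\simeq\rbar_\pi$, such that:
\begin{enumerate}
\item $\pi'$ is unramified above $S_1$.
\item Above $S_2$, the conductor of $\pi'$ equals the Artin conductor of $\rbar_\pi$.
\item At every other finite place, $\pi'$ and $\pi$ have the same inertial type.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Theorem \ref{thm-main} with $S\supseteq S_1\cup S_2$ and the following components. For $v\in S_1$, take $\cC_v=\cD_v^\ur$. For $v\in S_2$, take the minimally ramified lifts of \cite[\S2.4.4]{CHT08}. These are classified by a power series ring over $\cO$ in $n^2$ variables, so they form a component. They have the same Swan conductor and the same dimension of inertia invariants as $\rbar_\pi$, hence the same Artin conductor. At every other place of $S$, take the component containing $\rho_\pi$. The three assertions follow from local-global compatibility and Proposition \ref{prop-local}(3).
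\end{proof}

\end{document}
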